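# Which matrix product states can be prepared in constant depth with measurements?

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been open whether all matrix product states (MPS) can be prepared in constant depth using measurements and feedforward. We settle this for nearest-neighbour circuits on a line with a bounded ancilla per site. Every translation-invariant MPS can be prepared exactly and deterministically in constant depth, with at most nine rounds of measurement. The best previous depth was $O(\log\log N)$. In contrast, exact preparation of the W state needs depth $\Omega(\sqrt{\log\log N})$, and some MPS of bond dimension two cannot even be approximated in constant depth. For MPS built from one tensor and arbitrary boundary matrices, we give a necessary and sufficient condition for exact constant-depth preparation.

## 1. Introduction

### The problem

Consider $N$ sites on a line. Each holds a $d$-level system and an ancilla, of total dimension $q$, initially in the state $|0\rangle$. A *layer* consists of unitaries on disjoint pairs of neighbours, followed by on-site projective measurements. Every choice may depend arbitrarily on all earlier outcomes.

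The *depth* $T$ is the number of layers, and a *round* is a layer with a nontrivial measurement. A circuit prepares $\psi$ *exactly* if the $d$-level systems end in the state $\psi$ for every outcome that can occur.

A *tensor* $A$ is a family of $D\times D$ matrices $A^i$. Write

$$\psi_N(A,X)=\sum_{i_1,\dots,i_N}\operatorname{tr}(XA^{i_N}\cdots A^{i_1})\,|i_1\dots i_N\rangle,\qquad \mathcal G_N(A)=\{\psi_N(A,X):X\in M_D\}.$$

A *translation-invariant MPS* is a family $\psi_N(A,1)$ with $A$ fixed. Target vectors are always assumed nonzero, and their normalization is implicit.

Every pure state prepared in constant depth is an MPS of bounded bond dimension. About the converse, a September 2026 review states: "It remains open whether all MPS can be prepared in constant time using measurements and feedforward" [22].

### Previous results

- Lu, Lessa, Kim and Hsieh prepare MPS exactly in depth $O(\log N)$ [7].
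- Malz, Styliaris, Wei and Cirac prepare translation-invariant MPS to error $\epsilon$ in depth $O(\log\log(N/\epsilon))$ [8]. Murota et al. obtain exact preparation in depth $O(\log\log N)$ [9].
- Constant depth is known for special tensors: renormalization fixed points [11], the AKLT state [15], and tensors through which measurement defects can be pushed [6, 14, 16, 17, 23]. With periodic boundaries, the defect-pushing protocols generally need postselection.
- The no-go theorems of [14, 17] concern restricted protocols, such as fusion measurements followed by on-site corrections. I know of no earlier superconstant lower bound against all adaptive circuits for an MPS of bounded bond dimension.

The resource restrictions matter. The state $W_N\propto\sum_j|0\cdots1_j\cdots0\rangle$ has exact constant-depth circuits given more ancillas and connectivity [3], and approximate ones on a line [12]. With unrestricted ancillas and connectivity, every state has constant depth [4].

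### New results

The *transfer map* of $A$ is $E_A(x)=\sum_iA^ixA^{i\dagger}$. The tensor is *normal* if, after a rescaling and a similarity, $E_A$ is a channel whose powers converge to $x\mapsto\operatorname{tr}(x)\rho$ with $\rho>0$.

**Theorem 1.** For every tensor $A$ there are constants $T,q$ such that the following hold for all $N$.

(a) The state $\psi_N(A,1)$ can be prepared exactly in depth $T$ with at most nine rounds.

(b) If $A$ is normal and $E_A$ is diagonalizable, as is generically the case, then every open-boundary state $\psi_N(A,|u\rangle\langle v|)$ can be prepared exactly in depth $T$ with one round.

**Theorem 2.**

(a) Every circuit that prepares $W_N$ exactly satisfies $T^2\log q=\Omega(\log\log N)$.

(b) There are $N$-qubit MPS $\phi_N$ of bond dimension two, with site-dependent tensors, such that for any fixed $T,q$ the best achievable fidelity with $\phi_N$ tends to zero.

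To state the classification, put the $A^i$ in simultaneous block-triangular form with irreducible or zero diagonal blocks. Let $\hat A$ be the block-diagonal part.

**Theorem 3.** For any tensor $A$ and any matrices $X_N$, the following are equivalent.

1. The states $\psi_N(A,X_N)$ can be prepared exactly with bounded $T$ and $q$.
2. There is $c$ such that, for all $N>2c$, their reduced state on sites $c+1,\dots,N-c$ is supported in $\mathcal G_{N-2c}(\hat A)$.

If these conditions hold, nine rounds suffice. Otherwise $T^2\log q=\Omega(\log\log N)$ along a subsequence.

### The idea

The starting point is the mechanism analysed by Bachmann, Rahnama and Tournaire [1], following [18]. Measuring on-site Abelian charges replaces a string operator by a known scalar. Hidden string order then becomes a correlation between the endpoints of the string.

A generic MPS has no symmetry, so the mechanism does not apply directly. We show that a constant-depth unitary circuit can create the required group structure exactly. We factor a power of the transfer map as $RS$, in such a way that $SR$ is conjugation by a random element of a finite solvable group. Exchanging the factors is the elementary equivalence of symbolic dynamics [21], and it costs only constant depth. Charge measurements then prepare the resulting random walk.

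For the lower bounds we identify a semisimplicity property that survives each round for at least one outcome. The W state does not have it.

## 2. Tools

Two states are *locally equivalent* if they are related by a constant-depth unitary circuit whose ancillas start and end in $|0\rangle$. Merging a bounded number of sites affects only constants. Chains of bounded length can be prepared directly, so we ignore them.

**Kraus freedom.** Suppose two families $(A^i)$ and $(C^k)$ define the same completely positive (CP) map. Then a unitary on the index registers sends $\sum_i|i\rangle|0\rangle\otimes A^i$ to $\sum_k|0\rangle|k\rangle\otimes C^k$. Thus one tensor can be replaced by the other inside an MPS by a local unitary.

**Canonical form.** Call a tensor $B$ on $V=\bigoplus_{\alpha=1}^bV_\alpha$ *mixing* if it is block diagonal, $E_B$ is trace preserving, and

$$E_B^m(x)\longrightarrow\sum_\alpha\operatorname{tr}(\Pi_\alpha x)\rho_\alpha\qquad(m\to\infty).\tag{1}$$

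Here $\Pi_\alpha$ projects onto $V_\alpha$, and $\rho_\alpha$ is a density matrix of full rank on $V_\alpha$.

We use the standard canonical form [5, 10] in the following way. If $\hat A\ne0$, there are an integer $k$ and a mixing tensor $B$, with physical space $(\mathbb C^d)^{\otimes k}$, such that

$$\mathcal G_{kn}(\hat A)=\mathcal G_n(B)\quad\text{for all }n\ge1.\tag{2}$$

Indeed, blocking splits the nonzero irreducible blocks into normal ones. Keep one trace-preserving representative of each class up to similarity and scalar multiples. The mixed transfer maps between different representatives have spectral radius below one, which gives (1).

The next lemma is the charge-measurement mechanism in the form we need. The extension to solvable groups is known [2, 19].

**Lemma 4.** Let $G$ be a finite group of derived length at most $r$. The unitary

$$\Sigma_G|g_1,\dots,g_n\rangle=|x_1,\dots,x_n\rangle,\qquad x_j=g_j\cdots g_1,$$

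and its inverse can each be implemented exactly in constant depth with at most $r$ rounds.

*Proof.* First let $G$ be Abelian, written additively. Prepare registers $y_j$ in uniform superposition and set $y_0=0$. Replace $g_j$ by $s_j=g_j-y_j+y_{j-1}$, and measure all $s_j$. Each outcome has amplitude $|G|^{-n/2}$, independently of the input, and leaves

$$y_j=x_j-(s_1+\dots+s_j).$$

The last sum is now a known number, which we add on site. For zero input, the state before measurement is the cluster state, and this identity is its string order.

For the inverse, compute $g_j=x_j-x_{j-1}$ in new registers and measure the $x_j$ in the Fourier basis. The resulting phase is a known character of $(x_j)_j$, hence of $(g_j)_j$. It is corrected on site.

In general, let $\Gamma$ be the last nontrivial term of the derived series. Choose a section $\theta:G/\Gamma\to G$ with $\theta(1)=1$, and store $g$ as $(\bar g,\theta(\bar g)^{-1}g)$. By induction, apply $\Sigma_{G/\Gamma}$ to the first components. Controlled on $\bar x_{j-1}$ and $\bar x_j$, map the second component bijectively to

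$$\gamma_j=\theta(\bar x_j)^{-1}g_j\,\theta(\bar x_{j-1})\in\Gamma .$$

Applying $\Sigma_\Gamma$ gives $\gamma_j\cdots\gamma_1=\theta(\bar x_j)^{-1}x_j$, as required. Reversing these steps gives the inverse. ∎

A register of bounded dimension can also be teleported between the two ends in one round, by entanglement swapping.

Let $\mu$ be a probability distribution on $G$. Let $F$ map $G$ to vectors in two bounded registers, one at each end of the line. Define the *group state*

$$\Phi(\mu,F)=\sum_{g_1,\dots,g_n}\prod_j\sqrt{\mu(g_j)}\;|g_1\dots g_n\rangle\otimes F(g_n\cdots g_1).$$

**Lemma 5.** If $G$ has derived length at most three and $\|F(g)\|$ is a nonzero constant, then $\Phi(\mu,F)$ can be prepared exactly in constant depth with six rounds.

*Proof.* Prepare $(\sum_g\sqrt{\mu(g)}|g\rangle)^{\otimes n}$ and apply $\Sigma_G$. Controlled on $x_n$, prepare the normalized vector $F(x_n)$ at the right end. Apply $\Sigma_G^{-1}$, and in parallel teleport the left register to the left end. ∎

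## 3. Constant-depth preparation

### Factoring the transfer map

Unital channels near the completely depolarizing channel are mixtures of unitaries [20]. We need a related statement for nonunital channels with several sectors, in which the unitaries form a solvable group.

**Lemma 6.** Let $B$ be mixing. There exist

- an integer $m\ge1$,
- a space $Y=\bigoplus_{\alpha=1}^bY_\alpha$, with $Y_\alpha=\mathbb C^p$ and projections $P_\alpha$,
- a finite group $G\subset U(Y)$ of derived length at most three, and
- a strictly positive probability distribution $\mu$ on $G$,

with the following property. Put $E=E_B^m$. For each $\alpha$, let $\ell_0^\alpha$ be the image under $E$ of any density matrix on $V_\alpha$. Then there are CP maps $S_j:\operatorname{End}V\to\operatorname{End}Y$ and $R_j:\operatorname{End}Y\to\operatorname{End}V$, for $j\ge1$, such that

$$R_jS_j=E,\qquad S_{j+1}R_j(z)=\sum_g\mu(g)\,gzg^\dagger,\qquad S_1(\ell_0^\alpha)=P_\alpha/p.\tag{3}$$

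*Proof.* **The group.** Choose a prime $p\ge\max\{3,(\dim V)^2\}$. Let $G_0$ consist of the $p\times p$ monomial matrices whose nonzero entries are cube roots of unity and whose permutation is an affine map of $\mathbb F_p$. It has a normal series with Abelian factors $\mathbb Z_3^p$, $\mathbb Z_p$ and $\mathbb Z_{p-1}$. Let $G=G_0^b$ act blockwise on $Y$.

Let $\mathcal D_{\alpha\alpha}$ be the traceless diagonal matrices on $Y_\alpha$. For $\alpha\ne\beta$, let $\mathcal D_{\alpha\beta}=\operatorname{Hom}(Y_\beta,Y_\alpha)$. We claim that, under conjugation by $G$, each $\mathcal D_{\alpha\beta}$ is irreducible and occurs only once in $\operatorname{End}Y$.

The diagonal subgroup acts on the off-diagonal matrix units by distinct nontrivial characters. Also, $G$ permutes the units in $\mathcal D_{\alpha\beta}$ transitively, up to phases. This proves the claim for $\alpha\ne\beta$.

The diagonal subgroup fixes precisely the diagonal matrices, which decompose as $\bigoplus_\alpha(\mathbb CP_\alpha\oplus\mathcal D_{\alpha\alpha})$. Each $\mathcal D_{\alpha\alpha}$ is irreducible because the affine group is 2-transitive. Exactly the $\alpha$-th factor of $G$ acts nontrivially on it. This completes the claim.

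Suppose a linear map $t$ preserves every $\mathcal D_{\alpha\beta}$ and vanishes on the orthogonal complement of their sum. Fourier inversion on $G$ gives

$$t(z)=\sum_gf_t(g)\,gzg^\dagger,\tag{4}$$

with $f_t$ linear in $t$. If $t$ preserves Hermiticity, we may replace $f_t$ by its real part. Moreover $\sum_gf_t(g)=0$, because $t(1)=0$. Finally,

$$\frac1{|G|}\sum_g gzg^\dagger=\sum_\alpha\operatorname{tr}(P_\alpha z)P_\alpha/p.\tag{5}$$

**The maps.** Let $\mathcal X=\{x:\operatorname{tr}(\Pi_\alpha x)=0\text{ for all }\alpha\}$. It is preserved by $E$. Choose a Hilbert–Schmidt isometry $J:\mathcal X\to\operatorname{End}Y$ that sends the $(\alpha,\beta)$ block into $\mathcal D_{\alpha\beta}$ and satisfies $J(x^\dagger)=J(x)^\dagger$. Our choice of $p$ allows this. Define $J$ on Hermitian elements for $\alpha=\beta$, arbitrarily for $\alpha<\beta$, and by taking adjoints for $\alpha>\beta$.

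Put $\ell_j^\alpha=E^j(\ell_0^\alpha)$, and define

$$S_j(x)=\sum_\alpha\operatorname{tr}(\Pi_\alpha x)\frac{P_\alpha}p+\varepsilon J\Big(x-\sum_\alpha\operatorname{tr}(\Pi_\alpha x)\ell_{j-1}^\alpha\Big),$$

$$R_j(z)=\sum_\alpha\operatorname{tr}(P_\alpha z)\ell_j^\alpha+\varepsilon^{-1}E(J^*z).\tag{6}$$

We have $J^*J=\mathrm{id}$ and $J^*P_\alpha=0$. Substitution gives the first and third identities of (3), together with

$$S_{j+1}R_j(z)=\sum_\alpha\operatorname{tr}(P_\alpha z)P_\alpha/p+JEJ^*(z).\tag{7}$$

By (1), $E|_{\mathcal X}\to0$ as $m\to\infty$. Apply (4) to $t=JEJ^*$ and use (5). The second identity of (3) follows with $\mu=|G|^{-1}+f_t$, which is strictly positive for large $m$.

**Complete positivity.** Both maps preserve Hermiticity and send $(\alpha,\beta)$ blocks to $(\alpha,\beta)$ blocks. Their Choi matrices are therefore Hermitian and supported on $\bigoplus_\alpha V_\alpha\otimes Y_\alpha$.

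On this space, the first term of $S_j$ has Choi matrix $1/p$. The second term is $O(\varepsilon)$, uniformly over all density matrices $\ell_{j-1}^\alpha$. Fix $\varepsilon>0$ so that all $S_j$ are CP, whatever the value of $m$.

Now let $m\to\infty$. By (1), $R_j$ tends to $z\mapsto\sum_\alpha\operatorname{tr}(P_\alpha z)\rho_\alpha$, uniformly in $j$ and in the $\ell_0^\alpha$. The Choi matrix of this limit is positive definite on the same space. Hence all $R_j$ are CP for large $m$. ∎

### Exchanging the factors

Let $H_L,H_R$ be bounded registers at the two ends. The vectors in $H_L\otimes\mathcal G_n(B)\otimes H_R$ are those of the form

$$\Psi(B,\Lambda)=\sum_{i_1,\dots,i_n}|i_1\dots i_n\rangle\otimes\Lambda(B^{i_n}\cdots B^{i_1}),$$

where $\Lambda:\operatorname{End}V\to H_L\otimes H_R$ is linear. Call $\Lambda$ *open* if $\Lambda(Z)=(1\otimes vZ)u$ for a unit vector $u\in H_L\otimes V$ and a map $v:V\to H_R$.

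**Lemma 7.** If $B$ is mixing, then $\Psi(B,\Lambda)$ is locally equivalent to a group state $\Phi(\mu,F)$, with $G$ and $\mu$ from Lemma 6. If $b=1$ and $\Lambda$ is open, then $\|F(g)\|$ can be taken constant.

*Proof.* Absorb between $m$ and $2m-1$ initial sites into $H_L$, so that the remainder consists of $n'$ blocks of length $m$. In general take $\ell_0^\alpha=\rho_\alpha$.

In the open case with $b=1$, absorbing these sites changes $u$, and we instead take $\ell_0=\operatorname{tr}_{H_L}|u\rangle\langle u|$ for the new $u$. Since at least $m$ sites were absorbed, this is the image of a density matrix under $E$.

Choose Kraus operators $S_j^k$ and $R_j^l$, boundedly many for each map. By Kraus freedom and (3), replace the tensor of block $j$ by $(R_j^lS_j^k)_{k,l}$. Next pair the register $l$ of block $j$ with the register $k$ of block $j+1$. Replace $(S_{j+1}^kR_j^l)_{k,l}$ by $(\sqrt{\mu(g)}\,g)_g$.

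Each stage consists of bounded-range unitaries on disjoint registers. The result is a group state with

$$F(g)=\sum_{k,l}|k\rangle|l\rangle\otimes\Lambda(R_{n'}^l\,g\,S_1^k),$$

where $k$ is held at the left end and $l$ at the right. In the open case with $b=1$,

$$\|F(g)\|^2=\operatorname{tr}\big[v^\dagger v\,R_{n'}(gS_1(\ell_0)g^\dagger)\big].$$

This is independent of $g$, because $S_1(\ell_0)=1/p$. ∎

For other boundary conditions $\|F\|$ need not be constant. A second application of the same lemma avoids the postselection this would otherwise require.

**Proposition 8.** If $B$ is mixing, every nonzero $\Psi(B,\Lambda)$ can be prepared exactly with nine rounds. The depth and local dimension depend only on $B$, $\dim H_L$ and $\dim H_R$.

*Proof.* By Lemma 7 it suffices to prepare $\Phi(\mu,F)$. Using $\Sigma_G^{-1}$ and a simultaneous teleportation, we obtain it in three rounds from

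$$\Xi=\sum_{x_1,\dots,x_n}\prod_j\sqrt{\mu(x_jx_{j-1}^{-1})}\;|x_1\dots x_n\rangle\otimes F(x_n),\qquad x_0=1.$$

In $\Xi$, the whole register containing $F$ is held at the right end.

Define a tensor on $\mathbb C^G$, with physical index $(x',x)$, by

$$C^{(x',x)}=\sqrt{\mu(x'x^{-1})}\,|x'\rangle\langle x|.$$

Copying each $x_j$ to the next site turns $\Xi$ into $\Psi(C,\Lambda')$. Here $\Lambda'$ is open, with $u=|1\rangle$ and $v|x\rangle=F(x)$.

The channel $E_C$ dephases and then takes one step of the $\mu$-random walk. Since $\mu>0$, its powers converge to $z\mapsto\operatorname{tr}(z)\,1/|G|$. Thus $C$ is mixing with $b=1$. Lemma 7 applied to $C$, followed by Lemma 5, prepares $\Xi$ in six rounds. ∎

**Proof of Theorem 1(a).** We have $\psi_N(A,1)=\psi_N(\hat A,1)$. Use (2), put the last $N\bmod k$ sites in $H_R$, and apply Proposition 8. ∎

**Proof of Theorem 1(b).** We may assume that $A$ is mixing with $b=1$. The space $\mathcal X$ has a basis of eigenvectors of $E_A$ consisting of $r$ Hermitian matrices and $s$ pairs $e,e^\dagger$.

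Put $\Gamma=\mathbb Z_2^r\times\mathbb Z_3^s$ and $Y=\mathbb C^\Gamma$. Let $J$ send this basis to distinct nontrivial characters, regarded as diagonal matrices, compatibly with adjoints. Let $J^+$ invert $J$ and vanish on all other characters and on all off-diagonal matrices.

Define $S_j,R_j$ as in (6), with $p=|\Gamma|$ and with $J^+$ in place of $J^*$. As before, these maps are CP for small $\varepsilon$ and large $m$, and they satisfy $R_jS_j=E$ and $S_1(\ell_0)=1/|\Gamma|$.

The channel (7) now kills off-diagonal matrices and has every character as an eigenvector. It therefore acts on the diagonal by convolution with a probability distribution $\mu$, and has Kraus operators $\sqrt{\mu(y'-y)}|y'\rangle\langle y|$.

The output of $S_1$ is diagonal, and $R_n$ depends only on the diagonal of its input. We may thus take their Kraus operators to be $|y\rangle\langle y|S_1^k$ and $R_n^l|y\rangle\langle y|$. Regroup as in Lemma 7 and erase duplicate labels. This gives the locally equivalent state

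$$\sum_y\prod_{j<n}\sqrt{\mu(y_{j+1}-y_j)}\;|y_1\dots y_n\rangle\otimes a(y_1)\otimes a'(y_n),$$

where $a,a'$ are vectors at the two ends and $\|a(y)\|^2=\langle y|S_1(\ell_0)|y\rangle=1/|\Gamma|$.

Prepare the increments with amplitudes $\sqrt\mu$, and prepare $y_n$ with amplitudes proportional to $\|a'(y_n)\|$. One application of $\Sigma_\Gamma$, from right to left and with the increments negated, produces all the $y_j$. Finally attach the normalized end vectors locally. ∎

## 4. The exact lower bound

### Local protocols

In a *local protocol*, each site initially shares a maximally entangled state of Schmidt rank $\chi$ with each neighbour. In each of $R$ rounds, every site applies an instrument $(M^t)_t$, with $\sum_tM^{t\dagger}M^t=1$, and broadcasts the outcome.

A circuit of depth $T$ and local dimension $q$ is simulated by a local protocol with

$$\chi=q^{2T},\qquad R=3T+1.\tag{8}$$

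For each gate, teleport one site to its neighbour, apply the gate and teleport back, and then perform the on-site measurements. In the last round, measure every register other than the output and reset it to $|0\rangle$. Local dimensions and numbers of outcomes are bounded in terms of $T$ and $q$.

### An invariant

A *chain* with $K$ steps consists of finite-dimensional spaces $V_0,\dots,V_K$, located at the *cuts*, and linear spaces $\mathcal K_j\subset\operatorname{Hom}(V_{j-1},V_j)$. Its *width* is $\max_j\dim V_j$. Products of spaces always mean linear spans. A chain can be restricted to a subset of its cuts by multiplying the intervening $\mathcal K_j$.

A *subchain* is a family $U_j\subset V_j$ with $\mathcal K_jU_{j-1}\subset U_j$. Sums, intersections and quotients are taken cut by cut. A subchain is *simple* if all $U_j$ are nonzero and

$$\mathcal K_ju=U_j\quad\text{for every }j\text{ and every }0\ne u\in U_{j-1}.$$

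A chain is *semisimple* if it is a direct sum of simple subchains. Both properties survive restriction to a subset of cuts.

A nonzero subspace $S\subset H_1\otimes\cdots\otimes H_N$ defines a chain. Let $V_j\subset H_{j+1}\otimes\cdots\otimes H_N$ be spanned by the contractions of vectors of $S$ with functionals on the first $j$ sites. Let $\mathcal K_j$ consist of the contractions on site $j$. For a single vector, the width is its largest Schmidt rank across a cut. Define

$$\kappa(S)=\max\{K:\text{the chain of }S\text{ is semisimple on some set of }K+1\text{ cuts}\}.$$

**Lemma 9.** Suppose a chain with $K$ steps is a sum, not necessarily direct, of at most $w$ simple subchains. Then every subquotient $L/Z$ is semisimple on an interval with $K'$ steps, where $K'+2\ge(K+2)/(w+1)^2$.

*Proof.* Let $U$ be simple and let $Y$ be any subchain. If $U_j\cap Y_j\ne0$, then $U_i\subset Y_i$ for all $i>j$. Delete the first such cut $j$, if there is one. On each remaining interval, either $U\cap Y=0$ throughout or $U\subset Y$ throughout.

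Apply this to each of the given simple subchains $U^i$, with $Y=L+U^1+\dots+U^{i-1}$. At most $w$ cuts are deleted. Some remaining interval has $K_1$ steps with $K_1+2\ge(K+2)/(w+1)$. On it, $V=L\oplus C$, where $C$ is a direct sum of some of the $U^i$.

Repeat the argument with $Z\oplus C$ in place of $L$. On a smaller interval, $V=Z\oplus C\oplus C'$ with $C'$ semisimple. There $L/Z\cong C'$. ∎

**Lemma 10.** Let $w\ge2$ and $K\ge4$. Suppose $S$ has width at most $w$ and $\kappa(S)\ge(9w^5K)^w$. For any on-site instruments there is a joint outcome $s$, with $M^sS\ne0$, such that every nonzero subspace $S'\subset M^sS$ has width at most $w$ and $\kappa(S')\ge K$.

The proof is a linear version of the minimal-rank argument for finite automata.

*Proof.* Put $k=(w+1)^2(K+2)$ and $m=2w(w^2+1)k$, so that $m\le9w^5K$. Restrict the chain of $S$ to $m^w$ steps on which it is a direct sum of simple subchains $V^\alpha$. There are at most $w$ summands. We omit the index of the cut when it is clear.

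A *word* $\sigma$ is a choice of outcomes for all sites in an interval of steps. Let $M^\sigma$ be the corresponding product operator. Let $\mathcal K^\sigma$ consist of the contractions with functionals $\varphi\circ M^\sigma$. These maps preserve each summand, and $\mathcal K^{\sigma\tau}=\mathcal K^\tau\mathcal K^\sigma$. Since

$$\varphi=\sum_\sigma(\varphi\circ M^{\sigma\dagger})\circ M^\sigma,$$

the spaces $\mathcal K^\sigma$ on an interval span all contractions on that interval.

Call $\sigma$ *alive in $\alpha$* if $\mathcal K^\sigma V^\alpha\ne0$, and *alive* if this holds for some $\alpha$. By simplicity, an alive word extends to an alive word on any larger interval. Simplicity also gives the following joining property.

> **(J)** Suppose $\sigma$ precedes $\tau$, with a nonempty gap between them. Let $x\in V^\alpha$ satisfy $\mathcal K^\sigma x\ne0$, and let $Y\subsetneq V^\alpha$ be a subspace at the start of $\tau$. Then some word $\gamma$ on the gap satisfies $\mathcal K^{\sigma\gamma}x\not\subset Y$.

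In particular, two separated words alive in $\alpha$ can be joined into a word alive in $\alpha$. For this, take $Y$ to be the common kernel of $\mathcal K^\tau$ in $V^\alpha$.

A *flag of length $h$* for $(\sigma,\alpha)$ is a sequence $U_1\subset\dots\subset U_h\subset V^\alpha$ such that

$$0\ne\mathcal K^\sigma U_1\subsetneq\dots\subsetneq\mathcal K^\sigma U_h.$$

Let $h_\alpha(\sigma)$ be the largest length of a flag, and put $h(\sigma)=\sum_\alpha h_\alpha(\sigma)\le w$. A word is alive exactly when $h(\sigma)\ge1$. The image of a flag at the start of a subword is a flag for that subword. Hence extending a word cannot increase any $h_\alpha$.

**Step 1: make the flag lengths constant.** For an interval $I$, let $\eta(I)\in\{1,\dots,w\}$ be the minimum of $h$ over alive words on $I$. Passing to a subinterval cannot decrease $\eta$.

Split the current interval into $m$ equal parts. If a part has larger $\eta$, pass to it and repeat. This happens at most $w-1$ times. We obtain an interval $I$ whose $m$ nonempty parts all have the value $\eta(I)$.

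Choose a minimizing word on every second part. At least $(w^2+1)k$ of these words are alive in one common summand. Call them *seeds*.

An alive word inside $I$ that contains a seed has the same vector $(h_\alpha)_\alpha$ as that seed, because no entry can increase and the sum cannot fall below $\eta(I)$. Any two seeds can be joined, so they have the same vector. Consequently:

> **(H)** All alive words inside $I$ that contain a seed have the same vector $(h_\alpha)_\alpha$.

Join consecutive groups of $k$ seeds. This gives $w^2+1$ separated alive words, which we call *windows*.

**Step 2: select a window.** Fix $\alpha$ with $h_\alpha\ge1$, and let $\sigma$ be a word as in (H). Call $x\in V^\alpha$ *low* for $\sigma$ if it lies in the first member of a flag of length $h_\alpha$. Let $\operatorname{Low}(\sigma)$ be the span of the low vectors.

Some low vector is not killed by $\mathcal K^\sigma$. Every vector of $V^\alpha$ killed by $\mathcal K^\sigma$ is low, since it can be added to all members of a flag. If $\sigma$, $\tau$ and $\sigma\gamma\tau$ are as in (H), then taking images of flags gives

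$$\operatorname{Low}(\sigma\gamma\tau)\subset\{x\in\operatorname{Low}(\sigma):\mathcal K^{\sigma\gamma}x\subset\operatorname{Low}(\tau)\}.\tag{9}$$

Suppose $w+1$ windows $\tau$ satisfy $\operatorname{Low}(\tau)\ne V^\alpha$. Start with $\sigma$ equal to the first of them. Choose $x\in\operatorname{Low}(\sigma)$ with $\mathcal K^\sigma x\ne0$. By (J), join the next such window $\tau$ so that $\mathcal K^{\sigma\gamma}x\not\subset\operatorname{Low}(\tau)$.

The joined word is alive, because $\operatorname{Low}(\tau)$ contains the kernel of $\mathcal K^\tau$ in $V^\alpha$. By (9), the dimension of $\operatorname{Low}$ has strictly decreased. It cannot decrease $w$ times, since it always lies between $1$ and $w$.

Thus at most $w$ windows fail for each $\alpha$. Some window $\tau$ therefore has $\operatorname{Low}(\tau)=V^\alpha$ for every $\alpha$ with $h_\alpha\ge1$.

**Step 3: find simple subchains.** Write $\tau=\tau_1\cdots\tau_k$, where each piece contains a seed, and let $c_0,\dots,c_k$ be the corresponding cuts. Consider the chain with spaces $V_{c_i}$ and maps $\mathcal K^{\tau_i}$. It has subchains

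$$Y_i=\mathcal K^{\tau_1\cdots\tau_i}V_{c_0},\qquad Z_i=\{z\in V_{c_i}:\mathcal K^{\tau_{i+1}\cdots\tau_k}z=0\},$$

with $Y_0=V_{c_0}$ and $Z_k=0$.

Let $x\in V^\alpha\setminus Z_0$ be low, with flag $U_1\subset\dots\subset U_{h_\alpha}$. Write $X_i$ and $U_a^{(i)}$ for the images of $\mathbb Cx$ and $U_a$ at the cut $c_i$. For any $y\in X_{i-1}\setminus Z_{i-1}$,

$$0\ne\mathcal K^{\tau_i}y\subset X_i\subset U_1^{(i)}\subsetneq\dots\subsetneq U_{h_\alpha}^{(i)}.$$

If $\mathcal K^{\tau_i}y\ne X_i$, then $\mathbb Cy\subset U_1^{(i-1)}\subset\dots\subset U_{h_\alpha}^{(i-1)}$ is a flag of length $h_\alpha+1$ for $\tau_i$. This contradicts (H). Hence $(X+Z)/Z$ is simple.

By Step 2, $V_{c_0}$ has a basis consisting of low vectors and vectors in $Z_0$. So $(Y+Z)/Z$ is a sum of at most $w$ simple subchains.

**Step 4: complete the outcome.** The space $V_{c_0}$ is spanned by the contractions of $S$ belonging to the various outcomes on its left. Since $\tau$ is alive, it has a left extension whose operator does not annihilate $S$. Completeness of the remaining instruments gives a full outcome $s$ with $M^sS\ne0$.

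Let $S'=M^sS_1$ with $S_1\subset S$. Let $L_i\subset Y_i$ be spanned by the contractions of $S_1$ with functionals $\varphi\circ M^s$ on the sites up to $c_i$. The chain of $S'$ at $c_i$ is the image of $L_i$ under the factors of $M^s$ to the right of $c_i$. The same description holds at every cut, so the width does not increase.

These factors annihilate $Z_i$. On the cuts $c_0,\dots,c_k$, the chain of $S'$ is therefore a quotient of $L/(L\cap Z)$, which is a subchain of $(Y+Z)/Z$. Lemma 9 gives $\kappa(S')\ge K$. ∎

We now iterate the lemma. Put $K_0=K$ and $K_{r+1}=(9w^5K_r)^w$. Induction gives

$$\log(9w^5K_r)\le(w+1)^r\log(9w^5K).\tag{10}$$

The initial state of a local protocol has a simple chain of width $\chi$, so its value of $\kappa$ is $N$. Take $w=\chi$. If $N\ge K_R$, Lemma 10 produces a branch of nonzero probability whose final state has $\kappa\ge K$. Equations (8) and (10) give the following.

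**Corollary 11.** If $\kappa(\psi_N)$ is bounded, exact preparation of $\psi_N$ requires $T^2\log q=\Omega(\log\log N)$.

### States with bounded invariant

**Lemma 12.** Let $\psi$ have width at most $w$. Let $\mathcal F$ be a family of functionals, each acting on an interval, with these properties:

- Any $k$ members acting on disjoint intervals jointly annihilate $\psi$.
- Every $\ell$ consecutive sites among $c+1,\dots,N-c$ contain the interval of a member that does not annihilate $\psi$.

Then $\kappa(\psi)<2wk\ell+2c$.

*Proof.* Otherwise, drop $c$ steps at each end of a semisimple restriction, and merge the remaining steps in groups of $\ell$. We obtain $2wk$ steps, each containing a member of $\mathcal F$ that does not annihilate $\psi$. Tensor this member with a suitable functional on the other sites of its step, to get a nonzero map $f_j\in\mathcal K_j$.

Among the $wk$ odd steps, $k$ of these maps are nonzero on the same simple summand. By simplicity, we can choose maps on the gaps so that the whole product is nonzero. These $k$ members of $\mathcal F$ then do not jointly annihilate $\psi$, a contradiction. ∎

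**Proof of Theorem 2(a).** Contracting $W_N$ with $\langle1|$ at one site gives a nonzero vector, and doing so at two sites gives zero. Lemma 12 yields $\kappa(W_N)<8$. Apply Corollary 11. ∎

## 5. Proof of the classification

Condition 2 of Theorem 3 implies condition 1, with nine rounds, by (2) and Proposition 8.

For the converse we may assume $\hat A\ne0$, since otherwise the states vanish for $N\ge D$. Block sites as in (2). Then block further until the $B^i$ span $\mathfrak A=\bigoplus_\alpha\operatorname{End}V_\alpha$. This is possible because the Choi matrix of the limit (1) has rank $\sum_\alpha(\dim V_\alpha)^2$.

We keep the names $A,\hat A,B$ for the blocked tensors and put leftover sites in $H_R$. The target is then $\psi=\Psi(A,\Lambda)$ on $n$ blocks.

Let $Q$ project onto $\mathcal G_2(\hat A)^\perp$, and put $f(j)=\|Q_{j,j+1}\psi\|^2$. For fixed $N$, the number $f(j)$ is a fixed linear function of

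$$E_A^{\,n-j-1}E_QE_A^{\,j-1},$$

where $E_Q$ is the transfer map of two blocks with $Q$ applied.

On the range $D^2+1\le j\le n-D^2-1$, both exponents are at least $D^2$, so the nilpotent part of $E_A$ does not contribute. Increasing $j$ then conjugates the displayed map by a fixed invertible map. By Cayley–Hamilton, $f$ obeys a linear recurrence of order at most $D^4$ that can be run in both directions. Hence one of two cases occurs.

**Case A: $f$ vanishes on the whole range.** Contract everything outside blocks $D^2+1,\dots,n-D^2$ with any functional. The resulting vector is supported in $\mathcal G_2(B)$ on every neighbouring pair.

Since $\mathcal G_1(B)\cong\mathfrak A^*$, this vector is a multilinear form on $\mathfrak A$ that depends on each neighbouring pair of arguments only through their product. The algebra $\mathfrak A$ has a unit, so the form is a linear function of the total product. The vector thus lies in $\mathcal G_{n-2D^2}(B)$. This is condition 2 for this $N$, with $c$ depending only on $A$.

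**Case B: $f$ has no $D^4$ consecutive zeros in the range.** Let $\mathcal F$ consist of the functionals on two neighbouring blocks that annihilate $\mathcal G_2(\hat A)$. Contracting the tensors with such a functional produces a strictly block-triangular matrix. Hence any $D$ of them on disjoint intervals annihilate $\psi$.

Whenever $f(j)\ne0$, some member at position $j$ does not annihilate $\psi$. The width of $\psi$ is at most $D^2$. Lemma 12 therefore bounds $\kappa(\psi)$ in terms of $A$ alone.

If Case B occurs for only finitely many $N$, condition 2 holds after enlarging $c$. Otherwise Corollary 11 gives the claimed lower bound along a subsequence, and condition 1 fails. ∎

## 6. The approximate lower bound

We use the relative-entropy argument familiar from parallel repetition [13]. Fidelity means $\langle\phi|\rho|\phi\rangle$, where $\rho$ is the output averaged over outcomes.

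**Proposition 13.** Given $T,q$, there is $m$ with the following property. For every $\delta>0$ and all sufficiently large $k$, no circuit with parameters $T,q$, on a line of any length, has fidelity at least $\delta$ with $W_m^{\otimes k}$ on its first $mk$ sites.

*Proof.* Pass to local protocols with the parameters (8). Define $K_r$ as in Section 4, with $w=\chi^2$ and $K_0=8$. Put $m=K_{R+1}+1$.

Suppose fidelity $\delta$ is achieved for arbitrarily large $k$. Add a round $R+1$ that tests each of the $k$ blocks with the projector onto $W_m\otimes|0\cdots0\rangle$. Order all outcomes first by round and then by block, treating any extra sites as one more block.

Let $P$ be the law of the outcomes, and let $P'$ be $P$ conditioned on all tests passing. Then $P'\le P/\delta$ and $D(P'\|P)\le\log(1/\delta)$. By the chain rule, some block other than the first and the $k$-th contributes at most $\log(1/\delta)/(k-2)$ to this relative entropy.

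For this block, record the following data in round $r$: its conditional state $\sigma_r$ just before its measurement, its instrument $M_r$, its outcome $s_r$, and its state $\rho_r$ just after. Let $\rho_0$ be its initial state. These records lie in a compact space independent of $k$. Take a weak subsequential limit of their laws under $P'$. The limit has four properties.

1. *Given $(\sigma_r,M_r)$, the outcome $s_r$ follows the Born rule.* Under $P$, this is its conditional law given the past. By Pinsker's inequality, the expected discrepancy under $P'$ tends to zero. Born probabilities are continuous, so the identity passes to the limit when tested against continuous functions.

2. *Almost surely $\operatorname{supp}\sigma_r\subset\operatorname{supp}\rho_{r-1}$.* Between these two times only other blocks act. Under $P$, the conditional mean of $\sigma_r$ is therefore $\rho_{r-1}$. This gives the inclusion for finite $k$, and also $\mathbb E_P\operatorname{tr}(\rho_{r-1}^{-1}\sigma_r)\le\Delta$. Here the inverse is taken on the support, and $\Delta$ is the dimension of the block. By Markov's inequality, the closed event $\{\sigma_r\le C\rho_{r-1}\}$ has $P'$-probability at least $1-\Delta/(C\delta)$. Pass to the limit and let $C\to\infty$.

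3. *Almost surely $M\sigma_rM^\dagger=\operatorname{tr}(M\sigma_rM^\dagger)\rho_r$, where $M=M_r^{s_r}$.* This is a closed condition.

4. *The final test passes almost surely.* It does so under every $P'$.

Let $\mathcal L_r$ be the set of block states whose support has width at most $w$ and satisfies $\kappa\ge K_{R+1-r}$. This condition and the conclusion of Lemma 10 are semialgebraic, by the Tarski–Seidenberg theorem. The events below are therefore measurable.

The support of $\rho_0$ is $\mathbb C^\chi\otimes(\text{internal entangled pairs})\otimes\mathbb C^\chi$. Its chain has width $\chi^2$ and is a direct sum of $\chi$ simple chains on the cuts $0,\dots,m-1$. Lemma 10 with trivial instruments, together with property 2, gives $\sigma_1\in\mathcal L_1$ almost surely.

Suppose $\sigma_r\in\mathcal L_r$ with positive probability, where $r\le R$. By property 1, an outcome supplied by Lemma 10 then occurs with positive probability. By properties 2 and 3, $\sigma_{r+1}\in\mathcal L_{r+1}$ with positive probability.

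Thus, with positive probability, the support of $\sigma_{R+1}$ has $\kappa\ge8$. Such a state is not $W_m\otimes|0\cdots0\rangle$. By property 1 the final test fails with positive probability, contradicting property 4. ∎

**Proof of Theorem 2(b).** For each $t$, choose $m_t,k_t$ from Proposition 13 for $T=t$, $q=2t$ and $\delta=1/t$, with $m_tk_t$ strictly increasing. Let

$$\phi_N=W_{m_t}^{\otimes k_t}\otimes|0\cdots0\rangle,$$

where $t$ is the largest index with $m_tk_t\le N$. This state has bond dimension two. For fixed $T,q$ and large $N$, the achievable fidelity is at most $1/t$, which tends to zero. ∎

## 7. Remarks

**The constants in Theorem 1 must depend on the tensor.** They cannot be bounded in terms of $d$ and $D$ alone. For fixed $N,T,q$, the set of averaged outputs is compact, so the set of exactly preparable states is closed. But $W_N$ is the limit, as $\epsilon\to0$, of the normalized states $\psi_N(A,1)$ with $A^0=\operatorname{diag}(1,e^{i\pi/N})$ and $A^1=\operatorname{diag}(\epsilon,0)$. A uniform bound would contradict Theorem 2(a).

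**Quantitative questions remain.** The constants in our construction are large and have not been optimized. We do not know the least number of rounds in Theorem 1(a). For bounded $q$, the optimal depth for $W_N$ lies between $\Omega(\sqrt{\log\log N})$ and $O(\log N)$.
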